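# Stein discrepancy controls total variation in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimension one, Stein's method gives $d_{TV}(\nu,\gamma_1)\le 2S$, where $S$ is the Stein discrepancy of $\nu$. We prove the same inequality, with the same constant, in every dimension and with no regularity assumption on $\nu$. For small $S$ we obtain the optimal constant $1/2$. This yields a dimension-free Malliavin–Stein bound and fourth moment theorem in total variation. For positive semidefinite Stein kernels we also prove total variation and HSI inequalities for log-concave targets and on manifolds with convex boundary. These involve no derivative of the curvature and no condition on the boundary beyond convexity. The proofs replace the Stein equation by nonlinear differential inequalities and use no Hessian estimate for the semigroup.

## 1. Introduction

Let $\mu=e^{-V}dx$ be a probability measure, with $V$ smooth, on $\mathbb R^n$ or on a compact connected $n$-dimensional Riemannian manifold $M$. Put $L=\Delta-\nabla V\cdot\nabla$. A matrix field $\tau\in L^2(\nu)$ is a *Stein kernel* of a probability measure $\nu$ if
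$$\int L_\tau f\,d\nu=0,\qquad L_\tau f:=\langle\tau,\nabla^2f\rangle-\nabla V\cdot\nabla f. \tag{1}$$
On $\mathbb R^n$ the test functions are $f\in C_c^\infty$. On $M$ they are the smooth functions satisfying the Neumann condition. Matrices carry the Hilbert–Schmidt norm, and the *Stein discrepancy* is given by
$$S^2=\int|\tau-\mathrm{Id}|^2\,d\nu .$$

We write $d_{TV}(\nu,\mu)=\sup_A|\nu(A)-\mu(A)|$ and denote the standard Gaussian measure by $\gamma_n$. If $\nu=h\mu$, then $H=\int h\log h\,d\mu$ is the relative entropy and $I=4\int|\nabla\sqrt h|^2d\mu$ is the Fisher information.

### Previous results

For $\mu=\gamma_1$ one has the classical bound
$$d_{TV}(\nu,\gamma_1)\le 2\int|\tau-1|\,d\nu\le 2S. \tag{2}$$
It holds because the solution of the Stein equation $Lf=g-\int g\,d\mu$ has bounded second derivative when $g$ is bounded. This property fails for $n\ge2$. Ledoux, Nourdin and Peccati [LNP] describe the multidimensional setting, where such inequalities are unavailable, as a main challenge. The known substitutes are as follows.

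* For $\gamma_n$, [LNP] proves $W_2\le S$ and the HSI inequality $H\le\frac12S^2\log(1+I/S^2)$. The latter controls total variation only when $I<\infty$, and loses a logarithm.
* For vectors of Wiener chaoses, [NPS] bounds total variation with a logarithmic loss and constants depending on the dimension and the orders. For fixed dimension and orders, [HMP] proves smooth convergence of the densities. For general Malliavin-smooth vectors, [NPY] bounds the distance over convex sets with a constant polynomial in $n$.
* For other targets, HSI inequalities rest on Hessian estimates for $e^{tL}$. They require a $\Gamma_3$ condition [LNP] or control of derivatives of the curvature [CTW1].
* For manifolds with boundary, Cheng, Thalmaier and Wang [CTW2, Theorem 5.4] state an HSI inequality with a factor $n^2$. They assume in addition that the inward normal satisfies $\nabla N\le0$ and $\nabla^2N+R(N)=0$. See also §5.4.

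To my knowledge, no dimension-free bound on total variation by $S$ alone was known.

### New results

**Theorem 1.** *On $\mathbb R^n$, suppose $a\,\mathrm{Id}\le\nabla^2V\le b\,\mathrm{Id}$ with $a>0$, and put $\kappa=b/a$. Let $\nu$ be any probability measure with a Stein kernel. For every bounded Borel function $g$,*
$$\int g\,d\nu\le\log\int e^g\,d\mu+2\big(\sqrt\kappa+\operatorname{osc}g\big)S^2, \tag{3}$$
*where $\operatorname{osc}g=\sup g-\inf g$. Moreover, $d_{TV}(\nu,\mu)\le2\kappa^{1/4}S$. In particular, for every $n$,*
$$\boxed{\,d_{TV}(\nu,\gamma_n)\le 2S.\,}$$
*There is also an absolute constant $C$ such that $d_{TV}(\nu,\gamma_n)\le\frac12S+CS^{4/3}$.*

Here $\nu$ may be singular, and $\tau$ need not be symmetric or positive. Applications are given in §3.

For a symmetric positive semidefinite kernel, define
$$S_0^2=\int|\sqrt\tau-\mathrm{Id}|^2d\nu\le S^2 .$$

**Theorem 2.** *Let $M$ be compact with convex or empty boundary. Let $\nu=h\mu$ have a symmetric positive semidefinite Stein kernel.*

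*(a) Suppose $\mathrm{Ric}+\nabla^2V\ge K>0$. Put $\alpha=\sup_{|v|=1}|R(\cdot,v)v|$ and $B=(1+2\sqrt n\,\alpha/K)S^2$. Then*
$$d_{TV}(\nu,\mu)\le S_0+S_0^2+\frac{2\alpha}{K}S_0S,\qquad H\le\frac B2\Big(1+\log_+\frac{2I}{KB}\Big).$$

*(b) Suppose the sectional curvature is nonnegative and $\nabla^2V\ge K\ge0$. Then*
$$d_{TV}(\nu,\mu)\le S_0+S_0^2,\qquad\text{and, if }K>0,\qquad H\le\frac{S_0^2}2\Big(1+\log_+\frac{I}{KS_0^2}\Big).$$
*Part (b) also holds for $M=\mathbb R^n$.*

On the round sphere with $V=0$ we have $\sqrt n\,\alpha/K\le\sqrt2$. So (a) is dimension-free on spheres and on all their smooth convex domains.

Section 5 shows that the leading terms $\frac12S$ and $S_0$ are optimal. It also shows that the $L^1$ bound in (2) has no analogue in dimension two, and that positivity cannot be dropped from Theorem 2. I do not know whether $\kappa$ can be removed from Theorem 1.

Throughout, the case of zero discrepancy is understood as a limit.

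### Sources of the method

Serre [Se] tested positive divergence-free tensors against Brenier potentials. Alvarez, Lasry and Lions [ALL] showed that convex envelopes preserve certain differential inequalities. Qualitative local relatives of Theorem 1 in fixed dimension, proved with singular integrals, appear in geometric measure theory [DR].

The main new observation is the following. Wherever the envelope of a Brenier potential differs from the potential, its Hessian has a large eigenvalue. That eigenvalue pays for the whole oscillation of a bounded test function.

Section 4 uses Cabré's form of the Alexandrov–Bakelman–Pucci argument [C], and infimal convolutions in the spirit of [BGL].

## 2. Proof of Theorem 1

Translate so that $V$ is minimal at $0$. The following lemma replaces the Stein equation.

**Lemma 3.** *Let $g$ be smooth and constant outside a compact set, with $\int e^gd\mu=1$ and $\operatorname{osc}g\le\omega$. Let $\Lambda>\sqrt\kappa$ and put*
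$$c=\frac{\Lambda-1-\log\Lambda-\omega}{(\Lambda-1)^2}.$$
*There is a function $f$ with globally Lipschitz gradient such that*
$$g+Lf+c\,|\nabla^2f|^2\le0\quad\text{almost everywhere}. \tag{4}$$

**Proof.** *Step 1: transport.* Let $\varphi$ be the convex function whose gradient pushes $e^g\mu$ to $\mu$. Both densities are smooth and positive on $\mathbb R^n$. By Caffarelli's regularity theory, in the form proved in [CF], $\varphi$ is smooth, $\nabla^2\varphi>0$, and
$$\log\det\nabla^2\varphi=g+V(\nabla\varphi)-V. \tag{5}$$

We claim that
$$\limsup_{|x|\to\infty}\frac{|\nabla\varphi(x)|}{|x|}\le\sqrt\kappa. \tag{6}$$
Fix $k>1$. Suppose $y=\nabla\varphi(x)\ne0$, and let $U$ be the unit ball centred at $x+ky/|y|$. For $z\in U$, monotonicity of $\nabla\varphi$ gives
$$(k+1)|\nabla\varphi(z)|\ge\nabla\varphi(z)\cdot(z-x)\ge y\cdot(z-x)\ge(k-1)|y|.$$
Hence $\int_Ue^gd\mu\le\mu\big(|\cdot|\ge\frac{k-1}{k+1}|y|\big)$. The left side is at least $e^{-(b/2+o(1))|x|^2}$, while $\mu(|\cdot|\ge r)\le e^{-(a/2-o(1))r^2}$. Letting $|x|\to\infty$ and then $k\to\infty$ proves (6).

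*Step 2: the envelope.* Put $w=\frac\Lambda2|x|^2-\varphi$. By (6), $w$ grows at least quadratically. Let $\bar w$ be its convex envelope. Since $w$ is continuous and superlinear, for each $x$ there are finitely many points $x_i$ and weights $\lambda_i>0$, summing to $1$, such that
$$x=\sum\lambda_ix_i,\qquad\bar w(x)=\sum\lambda_iw(x_i).$$
For every $v$,
$$\bar w(x+v)\le\sum\lambda_iw(x_i+v), \tag{7}$$
with equality at $v=0$. Since $\nabla^2w\le\Lambda\,\mathrm{Id}$, it follows that
$$0\le\bar w(x+v)+\bar w(x-v)-2\bar w(x)\le\Lambda|v|^2 .$$
Thus $\nabla\bar w$ is Lipschitz. Define
$$f=\bar w-\tfrac{\Lambda-1}2|x|^2 .$$

Fix a point $x$ where $\bar w$ is twice differentiable, and set
$$y=\Lambda x-\nabla\bar w(x)=x-\nabla f(x),\qquad A=\Lambda\,\mathrm{Id}-\nabla^2\bar w(x)=\mathrm{Id}-\nabla^2f(x).$$
Let $P$ be the affine function tangent to $\bar w$ at $x$. Then $w-P\ge0$ and $\sum\lambda_i(w-P)(x_i)=0$. So every $x_i$ minimizes $w-P$, and $\nabla w(x_i)=\nabla\bar w(x)$. Together with the second-order consequence of (7), this gives
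$$\nabla\varphi(x_i)=y+\Lambda(x_i-x),\qquad 0<\sum\lambda_i\nabla^2\varphi(x_i)\le A\le\Lambda\,\mathrm{Id}. \tag{8}$$

*Step 3: the equation survives as an inequality.* Put $q=\sum\lambda_i|x_i-x|^2$. The bounds on $\nabla^2V$ give
$$\sum\lambda_iV\big(y+\Lambda(x_i-x)\big)\ge V(y)+\frac{a\Lambda^2}2q,\qquad\sum\lambda_iV(x_i)\le V(x)+\frac b2q.$$
We have $a\Lambda^2\ge b$, and $\log\det$ is increasing and concave. So (5), (8) and the convexity of $V$ imply
$$\log\det A\ge\sum\lambda_ig(x_i)+V(y)-V(x)\ge\sum\lambda_ig(x_i)-\nabla V(x)\cdot\nabla f(x).$$
Let $a_j\in(0,\Lambda]$ be the eigenvalues of $A$. Since $\Delta f(x)=\sum(1-a_j)$, we obtain
$$g(x)+Lf(x)\le-\sum_j(a_j-1-\log a_j)+\Big(g(x)-\sum\lambda_ig(x_i)\Big). \tag{9}$$

*Step 4: absorbing the error.* If all the $x_i$ equal $x$, the last bracket vanishes. Otherwise $\bar w=P$ on a nontrivial segment starting at $x$. Then the positive semidefinite matrix $\nabla^2\bar w(x)$ has a zero eigenvalue, so $|\nabla^2f(x)|\ge\Lambda-1$. In both cases,
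$$g(x)-\sum\lambda_ig(x_i)\le\frac{\omega}{(\Lambda-1)^2}|\nabla^2f(x)|^2 .$$

The function
$$\frac{t-1-\log t}{(t-1)^2}=\int_0^1\frac{s\,ds}{1+s(t-1)}$$
is decreasing in $t>0$. Therefore
$$\sum_j(a_j-1-\log a_j)\ge\frac{\Lambda-1-\log\Lambda}{(\Lambda-1)^2}|\nabla^2f(x)|^2 .$$
Inserting these two bounds in (9) proves (4). ∎

**Proof of Theorem 1.** We first enlarge the class of test functions. Let $\chi\ge0$ be a smooth compactly supported cutoff equal to $1$ near $0$. Apply (1) to the compactly supported radial function with gradient $\chi(|x|/R)x$. Its Hessian is bounded uniformly in $R$, and $\nabla V\cdot x\ge a|x|^2$. Hence $\int|x|^2d\nu<\infty$. If $F$ is smooth with bounded Hessian, we can now apply (1) to $\chi(|x|/R)F$ and let $R\to\infty$. By dominated convergence, (1) holds for $F$.

Take $g$ and $f$ as in Lemma 3, and suppose $c>0$. Let a subscript $\delta$ denote mollification at scale $\delta\le1$. Since $\nabla V$ is Lipschitz,
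$$|L(f_\delta)-(Lf)_\delta|\le C'\delta(1+|x|),$$
with $C'$ independent of $\delta$. By (4) and Jensen's inequality, at *every* point,
$$g_\delta\le-L(f_\delta)-c|\nabla^2f_\delta|^2+C'\delta(1+|x|).$$
Integrate against $\nu$ and use (1):
$$\int g_\delta\,d\nu\le\int\Big(\langle\tau-\mathrm{Id},\nabla^2f_\delta\rangle-c|\nabla^2f_\delta|^2\Big)d\nu+O(\delta)\le\frac{S^2}{4c}+O(\delta).$$
Letting $\delta\to0$ and undoing the normalization of $g$ gives
$$\int g\,d\nu\le\log\int e^gd\mu+\frac{S^2}{4c}. \tag{10}$$
This extends to every Borel $g$ with $\operatorname{osc}g\le\omega$. Indeed, such a $g$ is a limit in $L^1(\mu+\nu)$ of smooth functions that are constant near infinity and take values in $[\inf g,\sup g]$.

Choose $\Lambda=1+t$ with $t=4(\sqrt\kappa+\omega)$. Since $\log(1+t)\le1+t/4$ and $1+\omega\le t/4$, we have $c\ge1/(2t)$. This proves (3).

For $g=\omega\mathbf 1_A$, Hoeffding's lemma gives $\log\int e^gd\mu\le\omega\mu(A)+\omega^2/8$. Thus
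$$d_{TV}(\nu,\mu)\le\frac\omega8+\frac{S^2}{4c\,\omega}. \tag{11}$$
With the above $\Lambda$ and $\omega=4\kappa^{1/4}S$, the right side is at most $\kappa^{1/4}S+2S^2$. This proves $d_{TV}\le2\kappa^{1/4}S$ when $S\le\frac12$. For $S>\frac12$ the bound is trivial.

Finally, let $\kappa=1$ and let $S$ be small. Take $\omega=2S$ and $\Lambda=1+\omega^{1/3}$. Then $c\ge\frac12-\frac43\omega^{1/3}$, and (11) gives $d_{TV}\le\frac12S+CS^{4/3}$. Enlarging $C$ covers all $S$. ∎

## 3. Consequences for normal approximation

**Corollary 4.** *For $\mu=\gamma_n$,*
$$\tfrac12\int\big(\sqrt{d\nu}-\sqrt{d\gamma_n}\big)^2\le6S^2 .$$
*If $\nu=h\gamma_n$, then for every $m\ge1$,*
$$H\le4\big(1+\log(1+m)\big)S^2+\int\log_+(h/m)\,d\nu .$$

Unlike HSI, this entropy bound requires no derivative of $h$.

**Proof.** Write $\nu=(1+r)\eta$ and $\gamma_n=(1-r)\eta$, where $\eta=(\nu+\gamma_n)/2$ and $|r|\le1$. On $[-1,1]$ we have $(e^r-1-r)(1-r)\le r^2$. Using also $\log s\le s-1$,
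$$\int r\,d\nu-\log\int e^rd\gamma_n\ge\int\big(2r^2-(e^r-1-r)(1-r)\big)d\eta\ge\int r^2d\eta .$$
By (3), the left side is at most $6S^2$. The first claim follows because the quantity to be bounded equals $\int(1-\sqrt{1-r^2})\,d\eta\le\int r^2d\eta$.

For the second claim, apply (3) to $g=\log\frac{1+\min(h,m)}2$. This function satisfies
$$\int e^gd\gamma_n\le1,\qquad\operatorname{osc}g\le\log(1+m),\qquad g\ge\tfrac12\log\min(h,m).\qquad∎$$

In the next statement, $D$ and $\delta$ are the Malliavin derivative and divergence on a Gaussian space.

**Corollary 5.** *Let $F=(F_1,\dots,F_n)$ with $F_i=\delta(u_i)\in\mathbb D^{1,2}$. Then*
$$d_{TV}(\mathrm{Law}(F),\gamma_n)\le2\Big(\sum_{i,j}\mathbb E\big(\langle u_i,DF_j\rangle-\mathrm{Id}_{ij}\big)^2\Big)^{1/2}.$$
*If $F$ has identity covariance and each $F_i$ lies in a Wiener chaos, of any order $q_i\ge1$, then*
$$d_{TV}(\mathrm{Law}(F),\gamma_n)\le2\sqrt{\mathbb E|F|^4-n(n+2)} .$$

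**Proof.** We may assume the sum is finite. Duality and the chain rule show that $\tau_{ij}(F)=\mathbb E[\langle u_i,DF_j\rangle\mid F]$ is a Stein kernel. Apply Theorem 1 and Jensen's inequality. For chaoses take $u_i=DF_i/q_i$. The sum is then at most $\mathbb E|F|^4-n(n+2)$, by [NR, proof of Theorem 4.3]. ∎

**Corollary 6.** *Let $X_1,\dots,X_N$ be i.i.d. centred vectors in $\mathbb R^n$ with identity covariance and Poincaré constant $C_P$. Then*
$$d_{TV}\Big(\mathrm{Law}\Big(\frac{X_1+\dots+X_N}{\sqrt N}\Big),\gamma_n\Big)\le2\sqrt{\frac{(C_P-1)n}{N}} .$$

**Proof.** By [CFP], $X_1$ has a Stein kernel with mean $\mathrm{Id}$ and $S^2\le(C_P-1)n$. The conditional expectation of $N^{-1}\sum\tau(X_i)$ given the sum is a Stein kernel of the normalized sum. By independence, its squared discrepancy is at most $(C_P-1)n/N$. ∎

The entropic bounds in [CFP] and [Q] assume finite Fisher information or finite entropy. Corollary 6 needs neither and applies to singular laws.

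## 4. Proof of Theorem 2

Until §4.5, $M$ is compact. In case (a), put $k=K/2$. In case (b), put $k=K$ and $B=S_0^2$, and omit all terms containing $\alpha$.

### 4.1 Geodesics near the boundary

Embed $M$ as a domain in a closed Riemannian manifold, whose exponential map we denote by $\exp$. Let $d$ be the intrinsic distance of $M$, let $M^\circ$ be its interior, and let $\rho$ be the distance to $\partial M$. By convexity, any two points of $M$ are joined by a geodesic in $M$ that realizes $d$ [BGS].

Convexity means $\nabla^2\rho\le0$ on $\partial M$. Hence $\nabla^2\rho\le C\rho\,\mathrm{Id}$ in a collar of the boundary. For a minimizing geodesic $\xi:[0,1]\to M$, the function $r=\rho\circ\xi$ therefore satisfies $r''\le\lambda^2r$ in the collar, with a uniform $\lambda>0$. As long as $\xi$ stays in the collar,
$$0\le r(t_0\pm t)\le r(t_0)\cosh\lambda t\pm r'(t_0)\frac{\sinh\lambda t}{\lambda}.$$
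This has two consequences.

* **(G1)** If $\xi(1)\in M^\circ$, then $r$ and $r'$ never vanish together. So $\xi((0,1])\subset M^\circ$, and $r'(0)>0$ if $\xi(0)\in\partial M$.
* **(G2)** If $\xi(1)$ lies in the collar of half the width, then $r'(1)\le Cr(1)$.

### 4.2 The test functions

Let $u\in C^2(M)$ satisfy the Neumann condition. Define
$$f(x)=\min_{y\in M}\Big(u(y)+\tfrac12d(x,y)^2\Big),\qquad T(y)=\exp_y\nabla u(y).$$
The function $f$ is Lipschitz. Let $x\in M^\circ$, let $y$ be a minimizer, and let $\xi$ be a minimizing geodesic from $y$ to $x$. Every curve $z:[0,1]\to M$ satisfies
$$f(z(1))\le u(z(0))+\tfrac12\int_0^1|\dot z|^2dt, \tag{12}$$
with equality for $z=\xi$.

The minimizer $y$ is interior. Otherwise, push the initial part of $\xi$ inward along $\nabla\rho$. By the Neumann condition and (G1), the right side of (12) has derivative $-r'(0)<0$, a contradiction.

Thus $\xi\subset M^\circ$, and all small variations $\exp_{\xi(t)}(\varepsilon X(t))$ are allowed in (12). The first variation gives $\dot\xi(0)=\nabla u(y)$, so $x=T(y)$.

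Taking $X(t)$ to be $t$ times a parallel field gives smooth upper barriers for $f$ with uniformly bounded Hessians. So $f$ is locally semiconcave in $M^\circ$, with a uniform constant. By Alexandrov's theorem it is twice differentiable almost everywhere.

At such a point, the first variation also gives $\nabla f(x)=\dot\xi(1)$. Hence the minimizer $y=y(x)$ is unique. With $R_t=R(\cdot,\dot\xi)\dot\xi$, the second variation gives
$$\nabla^2f(X(1),X(1))\le\nabla^2u(X(0),X(0))+\int_0^1\big(|X'|^2-\langle R_tX,X\rangle\big)dt. \tag{13}$$

**Lemma 7.** *Let $\Gamma$ be the set of all minimizers for points $x\in M^\circ$. For every Borel $\phi\ge0$,*
$$\int\phi\,d\mu\le\int_\Gamma(\phi\circ T)\,e^{Lu}\,d\mu .$$

**Proof.** Let $y\in\Gamma$. In a parallel frame along $\xi$, let $Y$ solve $Y''+R_tY=0$ with $Y(0)=\mathrm{Id}$ and $Y'(0)=\nabla^2u(y)$. Then $Y(1)=dT(y)$.

By minimality, the right side of (13) is nonnegative whenever $X(1)=0$. This does not require differentiability of $f$. So there is no focal point before time $1$, that is, $\det Y>0$ on $[0,1)$.

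Put $j(t)=\log\det Y(t)-V(\xi(t))+V(y)$. Then $j(0)=0$ and $j'(0)=Lu(y)$. Since $Y'Y^{-1}$ is symmetric,
$$j''=-|Y'Y^{-1}|^2-(\mathrm{Ric}+\nabla^2V)(\dot\xi,\dot\xi)\le0 .$$
Hence $|\det dT|\,e^{V-V\circ T}\le e^{Lu}$ on $\Gamma$. As $T(\Gamma)=M^\circ$, the area formula completes the proof. ∎

**Lemma 8.** *With derivatives understood almost everywhere, $\int L_\tau f\,d\nu\ge0$.*

**Proof.** By (G2), $\partial_\rho f\le C\rho$ almost everywhere near $\partial M$. Fix a small $\varepsilon>0$. Mollify $f$ in a fixed finite atlas and patch with a fixed partition of unity. This gives smooth functions $f_i$ near $\{\rho\ge\varepsilon\}$ whose first and second derivatives converge almost everywhere to those of $f$. For large $i$,
$$|\nabla f_i|\le C,\qquad\nabla^2f_i\le C\,\mathrm{Id},\qquad\partial_\rho f_i\le C\varepsilon\ \text{ on }\{\varepsilon\le\rho\le2\varepsilon\},$$
with $C$ independent of $\varepsilon$ and $i$.

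Choose a smooth convex function $\zeta$ with $\zeta=1$ near $0$ and $\zeta(s)=s$ for $s\ge2$. In collar coordinates $(p,\rho)$, put
$$\tilde f_i(p,\rho)=f_i\big(p,\varepsilon\zeta(\rho/\varepsilon)\big),$$
and put $\tilde f_i=f_i$ elsewhere. Then $\tilde f_i$ is smooth on $M$ and satisfies the Neumann condition.

The only term in its Hessian containing $\varepsilon^{-1}$ is $\varepsilon^{-1}\zeta''\,(\partial_\rho f_i)\,d\rho\otimes d\rho$, which is bounded above. Thus $\nabla\tilde f_i$ is uniformly bounded and $\nabla^2\tilde f_i$ is uniformly bounded above. Since $\tau\ge0$, (1) gives
$$0=\int L_\tau\tilde f_i\,d\nu\le\int_{\{\rho\ge2\varepsilon\}}L_\tau f_i\,d\nu+C\int_{\{\rho<2\varepsilon\}}(1+\operatorname{tr}\tau)\,d\nu .$$
We have $L_\tau f_i\le C(1+\operatorname{tr}\tau)$ and $\nu\ll\mu$. Apply Fatou's lemma as $i\to\infty$, and then let $\varepsilon\to0$. If $\partial M$ is empty, only the mollification is needed. ∎

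**Lemma 9.** *Write $y=y(x)$ and $\ell=d(x,y)=|\nabla u(y)|$. Then*
$$-\int Lu(y)\,d\nu(x)\le S_0^2+\alpha\|\nabla u\|_\infty^2S, \tag{14}$$
$$\int\big(k\ell^2-Lu(y)\big)\,d\nu(x)\le B. \tag{15}$$

**Proof.** Fix a point $x$ where (13) holds. Put $E=\sqrt{\tau(x)}-\mathrm{Id}$, and work in a parallel orthonormal frame $(e_i)$ along $\xi$. For $0<\theta\le1$, let $\chi(t)=(t-1+\theta)_+/\theta$. Sum (13) over the fields $X_i=(\mathrm{Id}+\chi E)e_i$, and subtract the identity
$$\nabla V\cdot\nabla f(x)-\nabla V\cdot\nabla u(y)=\int_0^1\nabla^2V(\dot\xi,\dot\xi)\,dt .$$
The result is
$$L_\tau f(x)\le Lu(y)+\frac{|E|^2}\theta-\int_0^1\Big(\operatorname{tr}\big[R_t(\mathrm{Id}+\chi E)^2\big]+\nabla^2V(\dot\xi,\dot\xi)\Big)dt .$$

In case (b) the trace is nonnegative. Taking $\theta=1$ and applying Lemma 8 proves both claims.

In case (a), the matrix $(\mathrm{Id}+\chi E)^2-\mathrm{Id}$ vanishes for $t\le1-\theta$. Comparing eigenvalues shows that its norm is at most $|\tau-\mathrm{Id}|$. Therefore
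$$L_\tau f(x)\le Lu(y)-K\ell^2+\frac{|E|^2}\theta+\theta\alpha\ell^2|\tau-\mathrm{Id}| . \tag{16}$$
Taking $\theta=1$ and applying Lemma 8 gives (14).

For (15), we use
$$\inf_{0<\theta\le1}(p/\theta+q\theta)\le p+2\sqrt{pq},\qquad |E|\le|\tau-\mathrm{Id}|,\qquad|E|^2\le\sqrt n\,|\tau-\mathrm{Id}|.$$
The last bound follows from $(\sqrt s-1)^2\le|s-1|$. The infimum of the last two terms in (16) is thus at most
$$|E|^2+\frac K2\ell^2+\frac{2\alpha}K|E|^2|\tau-\mathrm{Id}|\le\frac K2\ell^2+\Big(1+\frac{2\sqrt n\,\alpha}K\Big)|\tau-\mathrm{Id}|^2 .$$
Lemma 8 now gives (15). ∎

We shall use three standard first-order facts about the Neumann semigroup $P_s=e^{sL}$; see [W, Chapter 3]. If the boundary is convex and $\mathrm{Ric}+\nabla^2V\ge K'>0$, then
$$|\nabla P_sG|^2\le\frac{K'}{e^{2K's}-1}\big(P_s(G^2)-(P_sG)^2\big), \tag{17}$$
$$P_s\phi(x)\le\log P_se^\phi(y)+\frac{K'd(x,y)^2}{2(e^{2K's}-1)}, \tag{18}$$
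$$H\le\int P_sh\log P_sh\,d\mu+\frac{1-e^{-2K's}}{2K'}\,I. \tag{19}$$
The last one combines de Bruijn's identity with the exponential decay of Fisher information.

### 4.3 Total variation

Let $g$ be a smooth function with values in $[0,1]$ on the closed manifold containing $M$. Fix $\omega>0$. We solve the nonlinear Neumann problem
$$Lu=\omega(p-G),\qquad G(y)=g(\exp_y\nabla u(y)),\qquad p=\int G\,d\mu. \tag{20}$$

To do so, send $u\in C^1(M)$ to the mean-zero Neumann solution of the linear equation with right side $\omega(p-G)$. This right side is bounded by $\omega$. By $W^{2,q}$ estimates, the map is continuous on $C^1(M)$ and has relatively compact range. Schauder's theorem gives a fixed point. Its gradient is Hölder continuous, hence so is $G$, and therefore $u\in C^2(M)$.

Lemma 7 with $\phi=1-g$ gives $1-\int g\,d\mu\le(1-p)e^{\omega p}$. Consequently,
$$p-\int g\,d\mu\le(1-p)(e^{\omega p}-1)\le p(1-p)(e^\omega-1)\le\frac{e^\omega-1}4 .$$

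In case (a), the representation $u=\omega\int_0^\infty(P_sG-p)\,ds$ and (17) yield
$$\|\nabla u\|_\infty\le\frac\omega2\int_0^\infty\sqrt{\frac K{e^{2Ks}-1}}\,ds=\frac{\pi\omega}{4\sqrt K}\le\frac\omega{\sqrt K}.$$

Since $T(y(x))=x$, equation (20) gives $-Lu(y(x))=\omega(g(x)-p)$. Hence (14) implies
$$\int g\,d\nu-\int g\,d\mu\le\frac{e^\omega-1}4+\frac{S_0^2}\omega+\frac{\alpha\omega S}K .$$
If $S_0\le\frac23$, take $\omega=2S_0$, use $e^\omega-1\le\omega+\omega^2$, and take the supremum over $g$. If $S_0>\frac23$, then $S_0+S_0^2>1$ and there is nothing to prove. This establishes both total variation bounds.

### 4.4 The HSI inequality

Assume $k>0$ and $I<\infty$. For smooth $\phi$ and $s>0$, put
$$\phi_s=\log P_se^\phi,\qquad t(s)=\frac{e^{2ks}-1}k,\qquad F(s,x)=\min_y\Big(\phi_s(y)+\frac{d(x,y)^2}{2t(s)}\Big).$$
Then $tF$ is the function $f$ of §4.2 for the Neumann function $u=t\phi_s$. Also,
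$$\partial_s\phi_s=L\phi_s+|\nabla\phi_s|^2,\qquad t'=2(1+kt).$$

For fixed $s$, the minimizer is unique for almost every $x$. At those points the envelope theorem gives
$$\partial_sF=L\phi_s(y)+\frac{\ell^2}{t^2}-\frac{t'\ell^2}{2t^2}=\frac{Lu(y)-k\ell^2}t .$$
The function $F$ is locally Lipschitz in $s$, uniformly in $x$. So we may differentiate under the integral, and (15) gives
$$\frac d{ds}\int F\,d\nu\ge-\frac B{t(s)} .$$

By (18) with $K'=k$, we have $P_s\phi\le F(s,\cdot)$. Moreover $F(s,\cdot)\le\phi_s$, and $\phi_s\to\log\int e^\phi d\mu$ uniformly as $s\to\infty$. Integrating from $s$ to $\infty$ and using the symmetry of $P_s$,
$$\int\phi\,P_sh\,d\mu\le\log\int e^\phi d\mu-\frac B2\log(1-e^{-2ks}).$$
Take the supremum over $\phi$, using the variational formula for entropy, and then apply (19). With $r=1-e^{-2ks}$,
$$H\le\frac{rI}{2k}-\frac B2\log r .$$
Letting $r\to\min(1,kB/I)$ gives $H\le\frac B2\big(1+\log_+\frac I{kB}\big)$. This is the claimed bound in both cases.

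### 4.5 The case $M=\mathbb R^n$

For $j>\min V$, the set $M_j=\{V\le j\}$ is a smooth compact convex domain. Given a Neumann function $u\in C^2(M_j)$, define $f$ on all of $\mathbb R^n$ by minimizing over $y\in M_j$. Choose $m>\max_{M_j}f$ and put $\hat f=\min(f,m)-m$.

The function $\hat f$ is Lipschitz and compactly supported, and $\nabla^2\hat f\le\mathrm{Id}$ in the sense of distributions. Mollification and Fatou's lemma give $\int L_\tau\hat f\,d\nu\ge0$.

At almost every $x\notin M_j$, the gradient of $\hat f$ is either $0$ or $x-y$ with $y\in M_j$. In the second case $\nabla V(x)\cdot(x-y)\ge V(x)-V(y)\ge0$. So $L_\tau\hat f\le\operatorname{tr}\tau$ almost everywhere outside $M_j$, and
$$\int_{M_j}L_\tau f\,d\nu\ge-\int_{\mathbb R^n\setminus M_j}\operatorname{tr}\tau\,d\nu .$$

Thus Lemma 8 holds for the normalized restriction of $\nu$ to $M_j$, up to an error $o(1)$ that is independent of $u$. That lemma was the only use of (1). Part (b) therefore holds for the normalized restrictions of $\nu$ and $\mu$, with $S_0^2+o(1)$ in place of $S_0^2$. Letting $j\to\infty$ completes the proof of Theorem 2. ∎

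## 5. Sharpness

### 5.1 The leading constants are optimal

On $\mathbb R$, let $\tau_m(x)=(1+\varepsilon\operatorname{sgn}\cos mx)^{-1}$ with $0<\varepsilon<1$. Let $\nu_m$ have density
$$p_m(x)\propto\frac1{\tau_m(x)}\exp\Big(-\int_0^x\frac{t\,dt}{\tau_m(t)}\Big).$$
Then $(\tau_mp_m)'=-xp_m$, so $\tau_m$ is a Stein kernel relative to $\gamma_1$. As $m\to\infty$, the exponential converges to $e^{-x^2/2}$ and is dominated by a Gaussian. Hence
$$d_{TV}\to\frac\varepsilon2,\qquad S^2\to\frac{\varepsilon^2}{1-\varepsilon^2},\qquad S_0^2\to2-\sqrt{1+\varepsilon}-\sqrt{1-\varepsilon}.$$
As $\varepsilon\to0$, we get $d_{TV}/S\to\frac12$ and $d_{TV}/S_0\to1$. Taking products with $\gamma_{n-1}$ gives the same limits in every dimension.

### 5.2 The $L^1$ bound fails in dimension two

Let $u\in C_c^\infty(\mathbb R^2)$, and identify $\gamma_2$ with its density. For small $\varepsilon$, the function $p=\gamma_2+\varepsilon\Delta u$ is a positive probability density. The field
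$$\tau=\mathrm{Id}-\frac\varepsilon p\Big(2\nabla^2u-(\Delta u+u)\,\mathrm{Id}+x\otimes\nabla u\Big)$$
satisfies $\sum_j\partial_j(p\tau_{ij})=-x_ip$, so it is a Stein kernel.

Suppose $d_{TV}\le C\int|\tau-\mathrm{Id}|\,d\nu$ held in general. Replacing $u$ by $u(\cdot/r)$ and letting $r\to0$ would give
$$\|\Delta u\|_1\le2C\,\|2\nabla^2u-\Delta u\,\mathrm{Id}\|_1 .$$
By Ornstein's theorem [O], this would force $\Delta$ to be a linear combination of $\partial_{11}-\partial_{22}$ and $\partial_{12}$, which is false.

### 5.3 Positivity is needed in Theorem 2

Let $M$ be the regular $m$-gon inscribed in the unit circle, with its corners rounded smoothly, convexly and symmetrically within distance $m^{-2}$ of the vertices. Let $\mu$ be uniform and $h=1+x_1$. For Neumann functions $f$, put
$$J(f)=\int h\,\Delta f\,d\mu=-\int\partial_1f\,d\mu .$$

Suppose $\|\nabla^2f\|_\infty\le1$. At the two ends of a rounded corner, the gradients differ by $O(m^{-2})$ and are parallel to lines meeting at angle $2\pi/m$. Both gradients are therefore $O(1/m)$. It follows that $|\nabla f|=O(1/m)$ on the whole boundary. The divergence theorem then gives $|J(f)|\le C/m$.

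Consequently, for some finite $q$ and all smooth Neumann $f$,
$$|J(f)|\le\frac{2C}m\|\nabla^2f\|_{L^q(\mu)} .$$
Otherwise, normalized mean-zero counterexamples with $q\to\infty$ would have a $C^1$-convergent subsequence. Its limit would be a Neumann function with $\|\nabla^2f\|_\infty\le1$ and $|J(f)|\ge2C/m$.

By the Hahn–Banach theorem, $J(f)=\int\langle\sigma,\nabla^2f\rangle\,d\mu$ for a symmetric field $\sigma$ with $\int|\sigma|\,d\mu\le2C/m$. The probability measure $\nu\propto(h+|\sigma|)\mu$ then has the Stein kernel
$$\tau=\frac{h\,\mathrm{Id}-\sigma}{h+|\sigma|}.$$
As $m\to\infty$, we have $S^2\le9\int|\sigma|\,d\mu\to0$, whereas $d_{TV}(\nu,\mu)\to2/(3\pi)$. So for kernels without a sign condition, $S$ does not control total variation uniformly over convex domains.

### 5.4 A remark on the Neumann Hessian formula

The HSI inequality of [CTW2] is derived from Theorem 4.1 of that paper, which does not hold as stated. On the half-line, with generator $\frac12\partial_x^2$, it reads
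$$(P_tf)''(0)=t^{-1}\,\mathbb E[f'(X_t)\beta_t],$$
where $\beta$ is a Brownian motion and $X_t=\beta_t-\min_{s\le t}\beta_s$. We have $\mathbb E[X_t\beta_t]=t/2$. For truncations of $f(x)=x^2$, the left side therefore tends to $2$ and the right side to $1$. The proofs above use no formula of this kind.
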